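\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal{L}}
\begin{document}

\title{Delaunay triangulations and the convergence of Regge calculus in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns piecewise Euclidean four-manifolds whose edge lengths satisfy Regge's discrete form of the Einstein equations \cite{Reg}. The curvature of such a manifold is carried by its triangles, and the equations say that a discrete Einstein--Hilbert action is stationary. Cheeger, M\"{u}ller, and Schrader \cite{CMS} proved that the discrete action converges to the smooth one. This does not decide whether the discrete equations describe Einstein metrics. Indeed, Brewin \cite{Bre} and Miller \cite{Mil} found numerically that when geodesic edge lengths are substituted into Regge's equations, the residual generally has the same order whether or not the metric is Einstein.

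Our purpose is to settle this question for closed Riemannian four-manifolds and uniformly Delaunay triangulations. We prove that a smooth metric is Einstein if and only if it is a limit of piecewise Euclidean metrics whose Regge residuals tend to zero in $L^{2}$. In particular, a smooth limit of exact solutions is Einstein. No curvature bound is assumed, since the equations supply one. For a nondegenerate Einstein metric we also construct convergent exact solutions of the equations transverse to the motions of the vertices.

The starting point is Glickenstein's study \cite{Gl} of dual volumes and the definiteness of discrete Laplacians, which ends by asking how much of Riemannian geometry can be recovered from triangulations. We find that positive dual lengths also control Regge's equations. At a vertex, the linearized equations say exactly that the curvature is a primitive class for the Voronoi cell. The Hodge--Riemann relations for that polytope then make the Gauss--Bonnet density positive.

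The paper is arranged as follows. Section \ref{regge} gives the definitions and states the convergence theorem. Section \ref{definite} proves the definiteness results, and Section \ref{limits} applies them to limits of solutions. Section \ref{linear} estimates the linearized equations on a curved manifold, and Section \ref{construction} constructs solutions. Section \ref{toward} discusses earlier work and what remains open.

The main new results are the convergence theorem (Theorem \ref{main}) and the discrete version of Berger's inequality (Theorem \ref{berger}).

\section{Regge calculus\label{regge}}

\subsection{Basic definitions}

Let $\mathcal{T}$ be a combinatorial triangulation of a closed four-manifold $M$. We write $v,e,t,f,\sigma$ for simplices of dimensions $0,1,2,3,4$. A \emph{Euclidean triangulation} $(\mathcal{T},\ell)$ assigns lengths $\ell_{e}$ which make each $\sigma$ a nondegenerate Euclidean simplex. Volumes are written $|t|$, $|\sigma|$, and so on, and $V=\sum|\sigma|$. Let $C(\sigma)$ be the circumcenter of $\sigma$. The dual length $|\bigstar f|$ is the signed distance between the circumcenters of the two simplices containing $f$. It is positive exactly when that pair is locally Delaunay \cite[Section 3.2]{Gl}.

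\begin{definition}
$(\mathcal{T},\ell)$ is \emph{$\theta$-Delaunay of size $h$} if $\ell_{e}\leq h$, $|\sigma|\geq\theta h^{4}$, and $|\bigstar f|\geq\theta h$ for all $e,\sigma,f$, and each vertex lies in at most $1/\theta$ simplices.
\end{definition}

The \emph{deficit} $\delta_{t}$ is $2\pi$ minus the sum of the dihedral angles at $t$. For a constant $\Lambda$, the Regge action is
\[
S=\sum_{t}|t|\,\delta_{t}-\Lambda V.
\]
By Schl\"{a}fli's formula,
\[
\frac{\partial S}{\partial(\ell_{e}^{2})}=G_{e}-\Lambda\frac{\partial V}{\partial(\ell_{e}^{2})},\qquad G_{e}=\sum_{t\supset e}\delta_{t}\frac{\partial|t|}{\partial(\ell_{e}^{2})}.
\]
The \emph{residual} is $E_{e}=h^{-2}\,\partial S/\partial(\ell_{e}^{2})$, and Regge's equations are $E=0$. The factor $h^{-2}$ puts $E$ on the scale of curvature. For functions on the simplices of a given dimension we use
\[
\langle u,w\rangle=h^{4}\sum uw,\qquad\|u\|^{2}=\langle u,u\rangle.
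\]
The \emph{curvature measure} is $\sum_{t}\delta_{t}\,\nu_{t}\otimes\nu_{t}\,dA_{t}$, where $\nu_{t}$ is a unit two-form normal to $t$ and $dA_{t}$ is area on $t$.

\subsection{Meshes on a Riemannian manifold}

Let $g$ be a smooth metric on $M$.

\begin{definition}
A \emph{$\theta$-Delaunay mesh} of size $h$ is a triangulation of $M$ which is realized by straight simplices in every normal coordinate ball of a fixed small radius, and which is $\theta$-Delaunay of size $h$ for the geodesic distances $\bar{\ell}_{e}$ between adjacent vertices.
\end{definition}

Boissonnat, Dyer, and Ghosh \cite{BDG} construct such meshes, with $\theta$ fixed and $h\rightarrow0$, on every closed Riemannian manifold. Since the simplices are uniformly nondegenerate, a fine mesh is also realized by straight simplices in any other coordinates with bounded derivatives. We say that lengths $\ell$ on a sequence of meshes \emph{converge to $g$} if $\max_{e}|\ell_{e}/\bar{\ell}_{e}-1|\rightarrow0$.

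A function $u$ on the edges, or \emph{edge field}, describes the lengths
\[
\ell_{e}^{2}=\bar{\ell}_{e}^{2}+h^{2}u_{e}.
\]
Then $E(u)$ is the gradient of $S(u)$ for $\langle\cdot,\cdot\rangle$. There is a unique piecewise constant symmetric tensor $\tilde{u}$ with $\tilde{u}(e,e)=h^{2}u_{e}$ for each edge vector $e$. Conversely, a symmetric tensor field $b$ gives the edge field
\[
(Ib)_{e}=h^{-2}\int_{0}^{1}b(\gamma_{e}',\gamma_{e}')\,ds,
\]
where $\gamma_{e}:[0,1]\rightarrow M$ is the geodesic edge. Moving the vertices with velocities $\xi$ changes $u$ at the rate
\[
(\Gamma\xi)_{e}=2h^{-2}\left[g(\xi,\gamma_{e}')\right]_{0}^{1}.
\]
For any vector field $X$ with vertex values $\xi$, the geodesic equation gives
\begin{equation}
I(\Lie_{X}g)=\Gamma\xi.\label{commute}
\end{equation}
Let $\mathcal{G}$ be the range of $\Gamma$. An edge field $u$ is \emph{transverse} if $\int\tilde{u}\cdot\tilde{w}=0$ on $(\mathcal{T},\bar{\ell})$ for all $w\in\mathcal{G}$. This is the discrete divergence-free condition, and it consists of four equations per vertex. Let $\mathcal{W}$ be the space of transverse fields.

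The smooth action is $\mathcal{S}(g)=\frac{1}{2}\int(R-2\Lambda)\,dV$, and
\[
d\mathcal{S}(g)\phi=-\frac{1}{2}\int\left(\Ric-\tfrac{1}{2}Rg+\Lambda g\right)\cdot\phi\,dV.
\]
Let $Q$ be its Hessian at $g$. A metric with $\Ric=\Lambda g$ is \emph{nondegenerate} if no nonzero divergence-free $b$ has $Q(b,\cdot)=0$. For $\Lambda\neq0$ this means that there are no infinitesimal Einstein deformations. Examples are $S^{4}$, $\mathbb{CP}^{2}$, and closed real and complex hyperbolic manifolds \cite[Chapter 12]{Bes}.

\begin{theorem}
\label{main}Let $(M,g)$ be a closed Riemannian four-manifold, let $\Lambda\in\mathbb{R}$, and take any sequence of $\theta$-Delaunay meshes with $\theta$ fixed and $h\rightarrow0$.

\begin{enumerate}
\item[(a)] Suppose lengths $\ell$ converge to $g$ and $\|E\|$ is bounded. Then $\sum\delta_{t}^{2}$ is bounded, and the curvature measures converge weakly to the curvature tensor of $g$. If $\|E\|\rightarrow0$, in particular if Regge's equations hold, then $\Ric=\Lambda g$.

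\item[(b)] If $\Ric=\Lambda g$, then for small $h$ there are lengths with
\[
\max_{e}|\ell_{e}/\bar{\ell}_{e}-1|+\|E\|\leq Ch^{\beta},
\]
where $\beta>0$ is an absolute constant and $C$ is independent of $h$.

\item[(c)] If $g$ is also nondegenerate, the lengths in (b) can be chosen so that $S$ is exactly stationary under every transverse variation.
\end{enumerate}
\end{theorem}

\section{Delaunay triangulations and definiteness\label{definite}}

\subsection{The star of a vertex}

Consider a flat star, that is, a triangulated neighborhood of a vertex $v=0$ in $\mathbb{R}^{4}$, with neighbors $p_{i}$. Its simplices span a complete simplicial fan. Let $x_{i}$ be the function, linear on each cone, which is $1$ at $p_{i}$ and $0$ at the other neighbors. Let $\mathcal{A}=\bigoplus\mathcal{A}^{k}$ be the graded ring of continuous piecewise polynomials on the fan, modulo the ideal generated by the globally linear functions. It is generated by the $x_{i}$. We need the following case of McMullen's Hodge--Riemann relations; see \cite{FK} for this formulation.

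\begin{theorem}
[\cite{McM}]\label{HR}There is a linear map $\int:\mathcal{A}^{4}\rightarrow\mathbb{R}$ such that
\[
\int x_{i}x_{j}x_{k}x_{l}=|\det(p_{i},p_{j},p_{k},p_{l})|^{-1}
\]
for each simplex $\{v,i,j,k,l\}$, and the resulting pairings $\mathcal{A}^{k}\times\mathcal{A}^{4-k}\rightarrow\mathbb{R}$ are nondegenerate. Suppose $\omega$ is piecewise linear and strictly convex across each wall of the fan. Then $\int a^{2}>0$ for every nonzero $a\in\mathcal{A}^{2}$ with $\omega a=0$.
\end{theorem}

We take $\omega=\sum|p_{i}|^{2}x_{i}$. On $\sigma$ this is $2C(\sigma)\cdot x$, so $\omega$ is strictly convex exactly when $|\bigstar f|>0$ for all $f\ni v$. It is then twice the support function of the Voronoi cell.

An infinitesimal variation of the edge lengths of the star is a piecewise constant symmetric tensor $b$. It corresponds to the continuous piecewise quadratic function
\[
a(x)=b(x,x)=\sum_{i,j}b_{ij}x_{i}x_{j},
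\]
where $b_{ij}$ is the variation of $p_{i}\cdot p_{j}$. A motion of the neighbors with piecewise linear velocity $X$ gives $a=2X\cdot x$, and these are exactly the quadratic elements of the ideal. Thus $\mathcal{A}^{2}$ is the space of variations modulo vertex motions. We denote derivatives along $b$ by dots, and the angle of $t$ at $v$ by $\alpha_{t,v}$.

\begin{lemma}
\label{formulas}On any flat star, for $t=\{v,i,j\}$ and $e=\{v,i\}$,
\[
\dot{\delta}_{t}=|t|\int ax_{i}x_{j},\qquad\dot{G}_{e}=\frac{1}{8}\int a\omega x_{i},\qquad-\sum_{t\ni v}\dot{\delta}_{t}\dot{\alpha}_{t,v}=\frac{1}{4}\int a^{2}.
\]
\end{lemma}

\begin{proof}
Both sides of the first formula vanish on the ideal. Both also vanish if $a=0$ on all simplices containing $t$. Modulo the ideal we can eliminate $x_{i}$ and $x_{j}$. We can then eliminate $x_{k}^{2}$, for $k$ in the link of $t$, by using a linear function which vanishes at $p_{i},p_{j}$ but not at $p_{k}$. So it suffices to take $a=2x_{k}x_{l}$, where $\{v,i,j,k,l\}$ is a simplex.

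The only dihedral angle at $t$ which changes is the one in this simplex. It is the angle between the projections $\bar{p}_{k},\bar{p}_{l}$ of $p_{k},p_{l}$ normal to $t$. Their lengths are fixed and their inner product has derivative $1$. Hence
\[
\dot{\delta}_{t}=\frac{1}{|\bar{p}_{k}\wedge\bar{p}_{l}|}=\frac{2|t|}{|\det(p_{i},p_{j},p_{k},p_{l})|},
\]
which is the first formula.

Heron's formula gives $\partial|t|/\partial(\ell_{e}^{2})=(|p_{j}|^{2}-p_{i}\cdot p_{j})/(8|t|)$. Therefore
\[
8\dot{G}_{e}=\int ax_{i}\sum_{j}\left(|p_{j}|^{2}-p_{i}\cdot p_{j}\right)x_{j}=\int ax_{i}(\omega-p_{i}\cdot x)=\int ax_{i}\omega.
\]

Radial motions of the $p_{i}$ change neither side of the last formula, so we may assume that all $b_{ii}=0$. Then $b_{ij}=-2|t|\dot{\alpha}_{t,v}$, and
\[
\int a^{2}=2\sum_{i<j}b_{ij}\int ax_{i}x_{j}=-4\sum_{t\ni v}\dot{\alpha}_{t,v}\dot{\delta}_{t}.
\]
\end{proof}

\begin{proposition}
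\label{star}There are $c,C>0$, depending only on $\theta$, such that every variation of a flat $\theta$-Delaunay star satisfies
\[
-\sum_{t\ni v}\dot{\delta}_{t}\dot{\alpha}_{t,v}\geq c\sum_{t\ni v}\dot{\delta}_{t}^{2}-C\sum_{e\ni v}\dot{G}_{e}^{2}.
\]
Moreover, the $\dot{\delta}_{t}$ with $t\ni v$ all vanish only for vertex motions.
\end{proposition}

\begin{proof}
The monomials $x_{i}x_{j}$ with $i\neq j$ span $\mathcal{A}^{2}$, and the $x_{i}$ span $\mathcal{A}^{1}$. By Lemma \ref{formulas} and the nondegeneracy of the pairings, $\dot{\delta}=0$ means $a=0$ in $\mathcal{A}^{2}$, and $\dot{G}=0$ means $\omega a=0$. By Theorem \ref{HR}, the left side is a quadratic form on $\mathcal{A}^{2}$ which is positive definite on the kernel of $\dot{G}$. This gives the inequality for one star.

The spaces $\mathcal{A}^{2}$ have constant dimension for a given combinatorial type, since a star is infinitesimally rigid. So the constants can be chosen locally uniformly. Up to scale, flat $\theta$-Delaunay stars form a compact set.
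\end{proof}

\begin{corollary}
\label{flat}On a $\theta$-Delaunay triangulation of a region in $\mathbb{R}^{4}$, every finitely supported variation away from the boundary satisfies $\sum\dot{\delta}_{t}^{2}\leq C\sum\dot{G}_{e}^{2}$.
\end{corollary}

\begin{proof}
Sum Proposition \ref{star} over $v$. The left sides cancel, because the angles of each triangle add to $\pi$.
\end{proof}

\subsection{A discrete version of Berger's theorem}

Berger proved that a closed Einstein four-manifold has $\chi\geq0$, with equality only if it is flat \cite[Theorem 6.32]{Bes}. The Euler characteristic in fact bounds the $L^{2}$ norm of its curvature. Here is the analogue for triangulations.

\begin{theorem}
\label{berger}There are $c,C>0$, depending only on $\theta$, such that every closed $\theta$-Delaunay Euclidean triangulation with $\max|\delta_{t}|\leq c$ satisfies
\[
c\sum_{t}\delta_{t}^{2}\leq\chi(M)+C\sum_{e}G_{e}^{2}.
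\]
If it solves Regge's equations with $\Lambda=0$, then $\chi(M)\geq0$, with equality only if it is flat.
\end{theorem}

The proof uses a form of the polyhedral Gauss--Bonnet formula (compare \cite{CMS}). Let $\Omega_{v}$ be the total solid angle at $v$, and put
\[
\kappa_{v}=2\pi^{2}-\Omega_{v}-\frac{1}{2}\sum_{t\ni v}\alpha_{t,v}\delta_{t}.
\]

\begin{lemma}
\label{GB}$\sum_{v}\kappa_{v}=2\pi^{2}\chi(M)$ and $d\kappa_{v}=-\frac{1}{2}\sum_{t\ni v}\delta_{t}\,d\alpha_{t,v}$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the sum of the ten dihedral angles of a simplex. The solid angles at its edges are areas of spherical triangles, and they add to $3\Theta-10\pi$. Gram's relation then shows that the solid angles at its vertices add to $\frac{\pi}{2}\Theta-2\pi^{2}$. If $n_{k}$ is the number of $k$-simplices, it follows that
\[
\sum_{v}\kappa_{v}=2\pi^{2}\left(n_{0}-\tfrac{1}{2}n_{2}+n_{4}\right).
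\]
This equals $2\pi^{2}\chi(M)$ by the Dehn--Sommerville relations $2n_{3}=5n_{4}$ and $2n_{1}=3n_{2}-5n_{4}$. The second formula follows from Schl\"{a}fli's formula for the spherical tetrahedra in the link, which reads $d\Omega_{v}=-\frac{1}{2}\sum\alpha_{t,v}\,d\delta_{t}$.
\end{proof}

\medskip
\begin{proof}
[Proof of Theorem \ref{berger}]Fix $v$ and scale so that $h=1$. If $\delta_{t}=0$ for all $t\ni v$, the link is a simply connected spherical manifold, so the star is flat. Flat stars form a submanifold of the space of edge lengths. Its tangent space consists of the vertex motions, which form the kernel of $d\delta$ by Proposition \ref{star}.

Write $|\delta|^{2}=\sum_{t\ni v}\delta_{t}^{2}$. By compactness, a $\theta$-Delaunay star with $|\delta|$ small is therefore obtained from a flat, uniformly Delaunay star by a variation of size $O(|\delta|)$. For this variation, $\delta=\dot{\delta}+O(|\delta|^{2})$ and $G=\dot{G}+O(|\delta|^{2})$. Both $\kappa_{v}$ and $d\kappa_{v}$ vanish on flat stars. Taylor's formula, Lemma \ref{GB}, and Proposition \ref{star} give
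\[
\kappa_{v}=-\frac{1}{4}\sum_{t\ni v}\dot{\delta}_{t}\dot{\alpha}_{t,v}+O(|\delta|^{3})\geq c|\delta|^{2}-C\sum_{e\ni v}G_{e}^{2}.
\]
Now sum over $v$.
\end{proof}

\subsection{The boundary of the Delaunay condition}

The lower bound on dual lengths cannot be dropped. Suppose that in a flat triangulation all simplices containing an edge $e$ have the same circumcenter, and vary $\ell_{e}$ alone. At every vertex, $\omega$ agrees with a single linear function on the support of $a$. Hence $\omega a=0$ in $\mathcal{A}^{3}$, and $\dot{G}=0$ on every edge. But $\dot{\delta}_{t}\neq0$ for a triangle $t$ opposite to $e$ in a simplex, because no other simplex contains both $t$ and $e$.

This happens for the main diagonals in the standard triangulation of a cubical torus, so the inequality of Theorem \ref{berger} fails there. The variation is the extra zero mode found by Ro\v{c}ek and Williams \cite{RW}.

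\section{Limits of solutions\label{limits}}

From now on, $A\lesssim B$ means $A\leq CB$ with $C$ independent of $h$, and $h$ is small.

\begin{proposition}
\label{weak}If lengths $\ell$ converge to $g$ and $\sum\delta_{t}^{2}$ is bounded, then the curvature measures converge weakly to $\Rm(g)\,dV$.
\end{proposition}

\begin{proof}
There are $O(h^{-4})$ triangles, so $h^{2}\sum|\delta_{t}|\lesssim1$. Let $\mu$ be any weak limit of the curvature measures. Take a coordinate ball $B$ of small fixed radius $\rho$, and draw the mesh straight. The piecewise Euclidean metrics then converge uniformly to $g$. Put $\Delta_{B}=\sum_{t\subset2B}\delta_{t}^{2}$. The constants below are independent of $\rho$.

We first choose frames. On each simplex meeting $B$, take a constant oriented orthonormal coframe $\vartheta_{\sigma}$. If $f=\sigma\cap\sigma'$, there is a unique $R_{f}\in SO(4)$ with $\vartheta_{\sigma'}=R_{f}\vartheta_{\sigma}$ on vectors tangent to $f$. Write $R_{f}=\exp a_{f}$ with $|a_{f}|$ minimal. The product of the $R_{f}^{\pm1}$ around $t$ is the rotation through $\delta_{t}$ in the plane normal to $t$.

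Choose the coframes by parallel transport along straight segments from a generic point $y\in B$. Then $R_{f}$ is the holonomy around a disk made of two thin triangles, which lies within $O(h)$ of a segment from $y$ to $f$. There are $O(\rho/h)$ triangles $t$ that close to the segment, and each meets the disk at most twice. Hence
\[
|a_{f}|^{2}\lesssim\frac{\rho}{h}\sum_{t\text{ near the segment}}\delta_{t}^{2}.
\]
The pairs $(y,x)\in B\times2B$ whose segment passes within $O(h)$ of a given point have measure $O(\rho^{5}h^{3})$. Summing over $f$ and averaging over $y$, we find a choice of $y$ for which
\begin{equation}
h^{2}\sum_{f}|a_{f}|^{2}\lesssim\rho^{2}\Delta_{B}.\label{frame}
\end{equation}

Let $\vartheta_{h}$ be the piecewise constant coframe. Let $[f]$ be the unit conormal of $f$ times its volume measure, and put $A_{h}=-\sum a_{f}[f]$. By (\ref{frame}), along a subsequence $A_{h}$ converges weakly to a skew-symmetric matrix of one-forms $A$ with $\int_{B}|A|^{2}\lesssim\rho^{2}\lim\Delta_{B}$. We may also assume that $\vartheta_{h}$ converges weakly to some $\vartheta$. We have
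\begin{equation}
d\vartheta_{h}=\sum_{f}[f]\wedge(R_{f}-1)\vartheta_{\sigma}.\label{torsion}
\end{equation}

We identify $\vartheta$ by an argument in the manner of Reshetnyak \cite{Res}. The forms $\vartheta_{h}$ are uniformly bounded, and the $d\vartheta_{h}$ are bounded as measures. So the $d\vartheta_{h}$ are precompact in $W_{\mathrm{loc}}^{-1,p}$ for every $p<\infty$. Under these conditions wedge products pass to weak limits \cite{RRT}. Thus $\vartheta^{1}\wedge\cdots\wedge\vartheta^{4}$ is the volume form of $g$. Also $|\vartheta|_{g}^{2}\leq4$ by convexity. By the inequality of arithmetic and geometric means, $\vartheta$ is orthonormal. The $L^{2}$ norms therefore converge, so $\vartheta_{h}\rightarrow\vartheta$ strongly in $L^{2}$.

In (\ref{torsion}), replacing $R_{f}-1$ by $a_{f}$ makes an error of mass $O(h^{3}\sum|a_{f}|^{2})$, which tends to zero. Strong convergence and (\ref{frame}) now give $d\vartheta=-A\wedge\vartheta$. Each $\ast\vartheta^{i}$ is a wedge product of the other three forms, so $d{\ast}\vartheta$ is in $L^{2}$ as well. Hence $\vartheta\in H_{\mathrm{loc}}^{1}$, and $A$ is the Levi-Civita connection of $g$ in this coframe. Its curvature is $dA+A\wedge A$.

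On the other hand, $dA_{h}$ is carried by the triangles, with coefficients $\sum_{f\supset t}\pm a_{f}$. Such a sum differs from the logarithm of the holonomy around $t$ by $O(\sum_{f\supset t}|a_{f}|^{2})$. So $dA_{h}$ is the curvature measure, written in the coframe $\vartheta_{h}$, up to an error whose mass is bounded by (\ref{frame}). Passing to the limit and using the strong convergence again,
\[
|\mu-\Rm(g)\,dV|(B)\lesssim\rho^{2}\lim\Delta_{B}.
\]
Cover $M$ by such balls with bounded overlap, and take a common subsequence. The total mass of $\mu-\Rm(g)\,dV$ is then $O(\rho^{2})$, and $\rho$ is arbitrary.
\end{proof}

\medskip
\begin{proof}
[Proof of Theorem \ref{main}(a)]For small $h$, the triangulations $(\mathcal{T},\ell)$ are uniformly Delaunay, and $\max|\delta_{t}|\rightarrow0$. Since $G_{e}=h^{2}E_{e}+O(h^{2})$, we have $\sum G_{e}^{2}\lesssim\|E\|^{2}+1$. Theorem \ref{berger} bounds $\sum\delta_{t}^{2}$, so Proposition \ref{weak} applies.

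Write $\tr_{t}$ for the trace along $t$. For smooth $\phi$,
\[
\langle E,I\phi\rangle=\frac{1}{2}\sum_{t}\delta_{t}\int_{t}\tr_{t}\phi-\frac{\Lambda}{2}\int\tr\phi+o(1).
\]
The contraction $\Ric-\frac{1}{2}Rg$ of $\nu_{t}\otimes\nu_{t}$ is minus the projection onto $t$. So the right side tends to $d\mathcal{S}(g)\phi$. If $\|E\|\rightarrow0$, the left side tends to zero.
\end{proof}

\section{The linearized equations\label{linear}}

Let $L=E'(0)$, which is symmetric, and let $D=h^{-2}\delta'(0)$. Both operators are local and have norm $O(h^{-2})$. We write $\|b\|_{k}$ for the $H^{k}$ norm of a tensor field. The aim of this section is the following elliptic estimate.

\begin{theorem}
\label{elliptic}Every edge field can be written as $u=Ib+w$, where $w\in\mathcal{G}$, the tensor $b$ is divergence-free and depends linearly on $u$, and
\[
\|b\|_{0}+\|w\|\lesssim\|u\|,\qquad\|b\|_{2}\lesssim\|Lu\|+\|u\|.
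\]
\end{theorem}

The proof occupies the rest of the section, along with some estimates needed later. In pointwise estimates, $|u|$ means the maximum of $|u_{e}|$ within distance $O(h)$ of the point considered. Similarly, $m_{k}(b)$ is the root mean square of $(b,\ldots,\nabla^{k}b)$ over a ball of radius $O(h)$. These balls have bounded overlap, so pointwise estimates add up to $L^{2}$ estimates.

When the mesh is drawn straight in a chart with Euclidean metric $g_{0}$, we write $I_{0},\Gamma_{0},D_{0},L_{0}$ for the operators of this flat triangulation with $\Lambda=0$. Note that $D_{0}\Gamma_{0}=L_{0}\Gamma_{0}=0$.

\subsection{Local expansions}

Tensors of class $H^{2}$ have traces on curves in dimension four, so $I$ is defined on $H^{2}$. It is onto, as one sees by placing a bump at the midpoint of each edge. Define
\[
\|u\|_{+}=\inf\{\|b\|_{2}:Ib=u\},\qquad\|F\|_{-}=\sup_{\|u\|_{+}\leq1}\langle F,u\rangle.
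\]

\begin{lemma}
\label{expand}The following estimates hold.

\begin{enumerate}
\item[(i)] $\|Ib\|\lesssim\|b\|_{0}+h^{2}\|b\|_{2}$, $\|b\|_{0}\lesssim\|Ib\|+h\|b\|_{2}$, and $\max|Ib|\lesssim|\log h|\,\|b\|_{2}$.

\item[(ii)] $|E(0)|\lesssim1$ and $|DIb|+|LIb|\lesssim m_{2}(b)$.

\item[(iii)] In a normal coordinate ball of radius $\rho\geq h$,
\[
|(D-D_{0})Ib|+|(L-L_{0})Ib|\lesssim\rho\,m_{2}(b)+m_{1}(b).
\]

\item[(iv)] Suppose $1\leq N\leq h^{-1}$, $\max|u_{1}|\lesssim h^{2}N$, and $\|u_{2}\|_{+}\leq|\log h|^{-2}$. Then
\[
\|E''(u_{1}+u_{2})[w,w']\|\lesssim|\log h|^{2}\left(\|w\|_{+}+N\|w\|\right)\|w'\|_{+}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Work on a patch of diameter $O(h)$, in coordinates with bounded derivatives. Let $A+B$ be an averaged Taylor polynomial of $b$, with $A$ constant and $B$ linear. The Bramble--Hilbert lemma and the trace theorem give, on the patch,
\begin{equation}
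Ib=I_{0}(A+B)+r,\qquad|A|\lesssim m_{0},\quad|B|\lesssim hm_{1},\quad|r|\lesssim h^{2}m_{2}.\label{taylor}
\end{equation}
Here the geodesic edges differ from straight segments by $O(h^{2})$ in $C^{1}[0,1]$. This only contributes to $r$, because a straight segment is critical for $\int A(\gamma',\gamma')$.

The Sobolev inequalities $\|b\|_{L^{q}}\lesssim q\|b\|_{2}$, with $q=|\log h|$, and $\|\nabla b\|_{L^{4}}\lesssim\|b\|_{2}$ give
\begin{equation}
\frac{\max m_{0}}{|\log h|}+\|m_{1}\|_{L^{4}}+\|m_{2}\|_{L^{2}}+\max(hm_{1}+h^{2}m_{2})\lesssim\|b\|_{2}.\label{sobolev}
\end{equation}
Since $I_{0}A$ determines $A$ on one simplex, (i) follows.

Let $\Phi(A,B,r)$ be either $\delta_{t}$ or $G_{e}$, evaluated on the flat patch perturbed by the edge field $I_{0}(A+B)+r$. It has bounded derivatives near the origin. The metric $g_{0}+A$ is flat, so $\Phi(A,0,0)=0$. Every linear $B$ is a Lie derivative of $g_{0}+A$ along a quadratic vector field, so $\partial_{B}\Phi(A,0,0)=0$. Consequently
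\begin{equation}
\Phi,\ \partial_{A}\Phi,\ \partial_{A}^{2}\Phi=O(|B|^{2}+|r|),\qquad\partial_{B}\Phi,\ \partial_{A}\partial_{B}\Phi=O(|B|+|r|).\label{Phi}
\end{equation}
Moreover, $E_{e}$ is $h^{-2}G_{e}$ plus a volume term with bounded derivatives.

In a normal ball of radius $\rho$, the geodesic lengths have $A=O(\rho^{2})$, $B=O(h\rho)$, and $r=O(h^{2})$. Inserting this and (\ref{taylor}) into (\ref{Phi}) gives (ii) and (iii).

For (iv), center the coordinates on the patch. Let $m_{k},m_{k}',m_{k}''$ belong to tensors of least norm representing $u_{2},w,w'$. The base point has $|B|\lesssim hm_{1}$ and $|r|\lesssim h^{2}(N+m_{2})$. So $|E''[w,w']|$ is bounded by a constant times
\begin{align}
&(N+m_{1}^{2}+m_{2})m_{0}'m_{0}''+(1+m_{1}+hm_{2})m_{0}'m_{1}''\nonumber\\
&\qquad+m_{1}'m_{1}''+(m_{0}'+hm_{1}'+h^{2}m_{2}')m_{2}'',\label{second}
\end{align}
plus the same expression with $m'$ and $m''$ exchanged. Apply (\ref{sobolev}), using the second inequality of (i) for the term containing $N$.
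\end{proof}

\subsection{Consistency}

\begin{lemma}
\label{consistent}If $b$ is small in $C^{2}$ and $\rho\geq h$ is small, then
\begin{equation}
|\langle E(Ib),I\phi\rangle-d\mathcal{S}(g+b)\phi|\lesssim\left(\rho^{2}+h/\rho\right)\|\phi\|_{0}+h\rho\|\phi\|_{2}.\label{C1}
\end{equation}
For all $b,\phi\in H^{2}$,
\begin{equation}
|\langle LIb,I\phi\rangle-Q(b,\phi)|\lesssim h^{1/6}\|b\|_{2}\|\phi\|_{2}.\label{C2}
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be an edge field on a flat triangulation. The linearized curvature of $\tilde{z}$, as a distribution, is $\sum\dot{\delta}_{t}\,\nu_{t}\otimes\nu_{t}\,dA_{t}$ (see \cite{Chr}, \cite{GN}). To recall why, note that $\tilde{z}$ is locally a Lie derivative away from the triangles. Near an interior point of $t$, it differs by a Lie derivative from the variation of a standard cone. The edges contribute nothing, since $\tilde{z}$ is bounded and cutting off a test function at distance $\varepsilon$ from them costs $O(\varepsilon^{-2}\varepsilon^{3})$. Thus, if $Q_{0}$ is the smooth Hessian at $g_{0}$ with $\Lambda=0$,
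\begin{equation}
Q_{0}(\tilde{z},\phi)=\frac{1}{2}\sum_{t}\dot{\delta}_{t}(z)\int_{t}\tr_{t}\phi.\label{distribution}
\end{equation}

Suppose first that $\phi$ is supported in a ball of radius $\rho$. After a quadratic change of coordinates, $g+b=g_{0}+q$ there, with $|\nabla^{j}q|\lesssim\rho^{2-j}$ for $j\leq2$. Let $z$ describe the given lengths relative to the straight triangulation in these coordinates. By (\ref{taylor}) and (\ref{Phi}),
\[
\tilde{z}=q+O(h\rho),\qquad\delta_{t}=\dot{\delta}_{t}(z)+O(h^{2}\rho^{2}),\qquad\delta_{t}=O(h^{2}).
\]
The derivatives of $|t|$ and $|\sigma|$ along $I\phi$ are $\frac{1}{2}\int_{t}\tr_{t}\phi$ and $\frac{1}{2}\int_{\sigma}\tr\phi$, with errors $O(\rho^{2}m_{0}+hm_{1}+h^{2}m_{2})$ per unit volume. We also have
\[
d\mathcal{S}(g+b)\phi=Q_{0}(q,\phi)-\frac{\Lambda}{2}\int\tr\phi+O\left(\rho^{2}\int|\phi|\right)
\]
and $|Q_{0}(\tilde{z}-q,\phi)|\lesssim h\rho\int|\nabla^{2}\phi|$. By (\ref{distribution}), the left side of (\ref{C1}) is at most $C\int(\rho^{2}m_{0}+hm_{1}+h\rho m_{2})$. A partition of unity at scale $\rho$, together with $\|\phi\|_{1}\lesssim\rho^{-1}\|\phi\|_{0}+\rho\|\phi\|_{2}$, gives (\ref{C1}).

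Now let $\|b\|_{C^{2}}\leq1$. Subtract the estimates (\ref{C1}) for $sb$ and for $0$, with $s=\rho=h^{1/3}$, and divide by $s$. The second derivatives in $s$ are bounded, by (\ref{second}). So the left side of (\ref{C2}) is $O(h^{1/3}\|b\|_{C^{2}}\|\phi\|_{2})$.

For $b\in H^{2}$, take a mollification $b_{\varepsilon}$ with $\|b_{\varepsilon}\|_{C^{2}}\lesssim\varepsilon^{-2}\|b\|_{2}$ and $\|b-b_{\varepsilon}\|_{0}\lesssim\varepsilon^{2}\|b\|_{2}$. By the symmetry of $L$ and Lemma \ref{expand}, the difference $b-b_{\varepsilon}$ contributes $O((\varepsilon^{2}+h^{2})\|b\|_{2}\|\phi\|_{2})$. Take $\varepsilon^{2}=h^{1/6}$.
\end{proof}

\subsection{Vertex motions}

We need to turn edge fields into smooth tensors. Let $\zeta$ be a radial mollifier whose radius is a small fixed multiple of $h$, and let $\eta_{v}$ be a smooth partition of unity at scale $h$. Put
\[
Ju=\sum_{v}\eta_{v}\,(\zeta\ast\tilde{u}),
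\]
where the term for $v$ is computed on the straight triangulation in normal coordinates at $v$. After rescaling by $h$, neighboring normal charts differ from a Euclidean motion by $O(h^{2})$ in every $C^{k}$ norm. Hence, near $v$, the tensor $Ju$ equals $\zeta\ast\tilde{u}$ computed in the chart at $v$, up to an error whose $j$-th derivatives are $O(h^{2-j}|u|)$. In the same chart,
\begin{equation}
\Gamma\xi=\Gamma_{0}\xi+O(h|\xi|),\qquad|(D-D_{0})u|+|(L-L_{0})u|\lesssim|u|.\label{near}
\end{equation}

\begin{lemma}
\label{gauge}For $w\in\mathcal{G}$,
\[
\|Dw\|+\|Lw\|\lesssim\|w\|,\qquad|\langle E(0),w\rangle|\lesssim h\|w\|.
\]
If $b$ is divergence-free, the component of $Ib$ in $\mathcal{G}$, for the splitting $\mathcal{W}\oplus\mathcal{G}$, has norm $O(h\|b\|_{2})$.
\end{lemma}

\begin{proof}
Write $w=\Gamma\xi$. Define a vector field $X$ in the same way as $Ju$, starting from the piecewise linear interpolant of $\xi$ in each chart. Then
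\begin{equation}
\Lie_{X}g=Jw+O(h|\xi|).\label{LX}
\end{equation}
By infinitesimal rigidity, on each patch $\xi=Y+\xi'$, where $Y$ is a Killing field of $g_{0}$ and $|\xi'|\lesssim h|\Gamma_{0}\xi|\lesssim h|w|+h^{2}|\xi|$. Mollification preserves $Y$, so
\[
|Y|+|\nabla Y|\lesssim m_{1}(X)+|w|+h|\xi|.
\]
In particular, $\|\xi\|\lesssim\|X\|_{1}+\|w\|$.

By (\ref{commute}), adding a Killing field of $g$ to $\xi$ does not change $w$. It changes $X$ by nearly the same field, so we may assume that $X$ is orthogonal to all Killing fields. Korn's inequality and (\ref{LX}) then give $\|X\|_{1}\lesssim\|w\|+h\|\xi\|$. Therefore $\|X\|_{1}+\|\xi\|\lesssim\|w\|$.

On a patch, $w=I(\Lie_{Y}g)+\Gamma\xi'$. By Lemma \ref{expand}(ii), $D$ and $L$ send the first term to $O(|Y|+|\nabla Y|)$. By (\ref{near}), they send the second to $O(|\xi'|/h)$. This proves the first estimate.

Near a vertex $v$, the geodesic lengths differ from the straight ones by an edge field $z=O(h^{2})$. So $E(0)$ is $L_{0}z$ plus the flat volume term plus $O(h^{2})$. The first two terms are orthogonal to flat motions of $v$, since $L_{0}$ is symmetric and such motions preserve volume. Summing over $v$ and using (\ref{near}), we get $|\langle E(0),\Gamma\xi\rangle|\lesssim h\|\xi\|$.

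Finally, mollification preserves integrals. Applying (\ref{taylor}) to one edge at a time,
\[
\int\widetilde{Ib}\cdot\tilde{w}=\int b\cdot Jw+O(h\|b\|_{2}\|w\|).
\]
By (\ref{LX}) we may replace $Jw$ by $\Lie_{X}g$, which is orthogonal to $b$.
\end{proof}

\begin{lemma}
\label{lift}Theorem \ref{elliptic} holds with $\|Du\|$ in place of $\|Lu\|$.
\end{lemma}

\begin{proof}
Put $d=h^{2}(|Du|+|u|)$. By (\ref{near}), the linearized deficits on a flat patch are $O(d)$. By the last statement of Proposition \ref{star} and compactness, on the star of $v$ we can write
\[
\tilde{u}=\Lie_{X_{v}}g_{0}+O(d),
\]
where $X_{v}$ is piecewise linear and depends linearly on $u$. This determines $X_{v}$ up to a Euclidean Killing field and an error $O(hd)$. Every translate of the support of $\zeta$ lies in some star, and the linearized curvature at $g_{0}$ vanishes on Lie derivatives. Hence the linearized curvature $\Rm'$ at $g$ satisfies $|\Rm'(Ju)|\lesssim h^{-2}d$.

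Set $\xi_{v}=(\zeta\ast X_{v})(v)-X_{v}(v)$. This vector is $O(h|u|)$, and it does not change when a Killing field is added to $X_{v}$. Consider an edge $e=\{v,v'\}$ in the chart at $v$. After adding a Killing field, $X_{v'}$ agrees with $X_{v}$ up to $O(hd)$ on the star of $e$. Joining the two fields with a cutoff gives a field $X$ on a tube about $e$ such that $\tilde{u}=\Lie_{X}g_{0}+O(d)$. Applying the flat version of (\ref{commute}) to $X$ and to $\zeta\ast X$, we obtain
\[
(IJu)_{e}=u_{e}+(\Gamma\xi)_{e}+O(d).
\]

Remove the last error by adding bumps of radius comparable to $h$ at the midpoints of the edges. This gives a smooth $b_{0}$ with
\[
Ib_{0}-u\in\mathcal{G},\qquad\|b_{0}\|_{0}\lesssim\|u\|,\qquad\|\Rm'(b_{0})\|_{0}\lesssim\|Du\|+\|u\|.
\]
Decompose $b_{0}=b+\Lie_{Z}g$ with $b$ divergence-free and $\|b\|_{0}+\|Z\|_{1}\lesssim\|b_{0}\|_{0}$. Then $w=u-Ib$ lies in $\mathcal{G}$ by (\ref{commute}). We have $\Rm'(\Lie_{Z}g)=\Lie_{Z}\Rm$, whose $L^{2}$ norm is $O(\|Z\|_{1})$. The pair $(\Rm',\operatorname{div})$ has injective symbol, so
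\[
\|b\|_{2}\lesssim\|\Rm'(b)\|_{0}+\|b\|_{0}\lesssim\|Du\|+\|u\|.
\]
The bound on $w$ follows from Lemma \ref{expand}(i), since $h^{2}\|Du\|\lesssim\|u\|$.
\end{proof}

\medskip
\begin{proof}
[Proof of Theorem \ref{elliptic}]Take $u=Ib+w$ from Lemma \ref{lift}. It suffices to show that $\|Du\|\lesssim\|Lu\|+\|u\|$.

Choose a partition of unity $\psi_{i}$ on normal balls of a small fixed radius $\rho$, with bounded overlap. The straight triangulations of these balls are uniformly Delaunay. Corollary \ref{flat} therefore gives $\|D_{0}I(\psi_{i}b)\|\leq C\|L_{0}I(\psi_{i}b)\|$, with $C$ independent of $\rho$.

Use Lemma \ref{expand}(iii) to replace $D_{0},L_{0}$ by $D,L$. At a point $x$, Lemma \ref{expand}(ii) applied to $(\psi_{i}-\psi_{i}(x))b$ shows that $LI(\psi_{i}b)$ differs from $\psi_{i}(x)LIb$ by at most $C_{\rho}(m_{1}+hm_{2})$. Summing over $i$,
\[
\|DIb\|\leq C\|LIb\|+(C\rho+C_{\rho}h)\|b\|_{2}+C_{\rho}\|b\|_{1}.
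\]
Interpolate $\|b\|_{1}$ between $\|b\|_{0}$ and $\|b\|_{2}$, and apply Lemmas \ref{gauge} and \ref{lift}. The result is
\[
\|Du\|\leq C\|Lu\|+(C\rho+C_{\rho}h)\|Du\|+C_{\rho}\|u\|.
\]
The middle term is absorbed by choosing first $\rho$ and then $h$ small.
\end{proof}

\section{Construction of solutions\label{construction}}

In this section $\Ric=\Lambda g$, so that $d\mathcal{S}(g)=0$.

\subsection{Correcting the geodesic lengths}

The residual $E(0)$ is bounded, and it is small on average by (\ref{C1}). We remove its oscillation by steepest descent for the squared linearized residual. Each step is local, which gives pointwise control of the correction.

\medskip
\begin{proof}
[Proof of Theorem \ref{main}(b)]Let $k=\lceil h^{-1/20}\rceil$ and $N=k^{5/2}$, so that $N$ is comparable to $h^{-1/8}$. Choose $\tau$ comparable to $h^{4}$ with $\tau L^{2}\leq1$. Put
\[
u_{1}=-\sum_{j=0}^{k-1}(1-\tau L^{2})^{j}\,\tau LE(0),\qquad F=E(0)+Lu_{1}=(1-\tau L^{2})^{k}E(0).
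\]
On an eigenvector of $L$ with eigenvalue $\lambda$, the operator defining $u_{1}$ has size at most $\min(k\tau|\lambda|,1/|\lambda|)\leq\sqrt{k\tau}$. The value of $u_{1}$ at an edge depends on only $O(k^{4})$ entries of $E(0)$, and each is bounded. Hence
\begin{equation}
\max|u_{1}|\lesssim\sqrt{k\tau}\,k^{2}\lesssim h^{2}N,\qquad E(u_{1})=F+O(h^{2}N^{2}),\label{corrector}
\end{equation}
where the second estimate uses only $|E''|\lesssim h^{-2}$.

Let $\phi=(1-\tau L^{2})^{k}F$. By the spectral theorem,
\[
\|F\|^{2}=\langle E(0),\phi\rangle,\qquad\|\phi\|\leq\|F\|,\qquad\|L\phi\|\lesssim h^{-2}k^{-1/2}\|F\|.
\]
Write $\phi=Ib+w$ as in Theorem \ref{elliptic}. Lemma \ref{gauge} and (\ref{C1}), with $\rho=hk^{1/4}$, give
\[
\|F\|^{2}\lesssim\left(h+\rho^{2}+\frac{h}{\rho}+\frac{\rho}{h\sqrt{k}}\right)\|F\|\lesssim k^{-1/4}\|F\|.
\]
Thus $\|E(u_{1})\|\lesssim h^{1/80}$ and $\max|u_{1}|\lesssim h^{15/8}$.
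\end{proof}

\subsection{Solving the transverse equations}

Assume now that $g$ is nondegenerate. Write $Q(b,\phi)=\int b\cdot P\phi$. The operator $P$ is symmetric and vanishes on Lie derivatives, so its values are divergence-free. The self-adjoint operator $P+\operatorname{div}^{\ast}\operatorname{div}$ is elliptic. It preserves the splitting into divergence-free tensors and Lie derivatives, and it is injective by nondegeneracy. Hence $P$ is an isomorphism from divergence-free $H^{2}$ tensors to divergence-free $L^{2}$ tensors.

\begin{lemma}
\label{inverse}There is a linear map $T$ on edge fields such that $\langle LTF-F,\psi\rangle=0$ for all $\psi\in\mathcal{W}$, and
\[
\|TF\|_{+}\lesssim\|F\|,\qquad\|TF\|\lesssim\|F\|_{-}+h^{1/6}\|F\|.
\]
\end{lemma}

\begin{proof}
For $u\in\mathcal{W}$, write $u=Ib+w$ as in Theorem \ref{elliptic}. Consider the square linear system for $u$ given by
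\[
\langle LIb-F,\psi\rangle=0\qquad(\psi\in\mathcal{W}).
\]
We estimate an arbitrary solution. The projections of $\mathcal{W}\oplus\mathcal{G}$ are uniformly bounded, so $\|u\|\lesssim\|Ib\|$. By Lemma \ref{gauge}, $\|Lu-LIb\|\lesssim\|u\|$. For $w'\in\mathcal{G}$ the same lemma gives $|\langle Lu,w'\rangle|=|\langle u,Lw'\rangle|\lesssim\|u\|\|w'\|$. Thus $\|Lu\|\lesssim\|F\|+\|u\|$. Theorem \ref{elliptic} and Lemma \ref{expand}(i) now give
\begin{equation}
\|b\|_{2}\lesssim\|F\|+\|b\|_{0}.\label{high}
\end{equation}

Choose a divergence-free $\phi$ with $P\phi=b$ and $\|\phi\|_{2}\lesssim\|b\|_{0}$. By Lemma \ref{gauge}, $I\phi$ is within $O(h\|b\|_{0})$ of $\mathcal{W}$. Using (\ref{C2}) and then the linear system,
\[
\|b\|_{0}^{2}=Q(b,\phi)=\langle F,I\phi\rangle+O\left(h^{1/6}\left(\|b\|_{2}+\|F\|\right)\|b\|_{0}\right).
\]
Together with (\ref{high}), this gives $\|b\|_{0}\lesssim\|F\|_{-}+h^{1/6}\|F\|$ and $\|b\|_{2}\lesssim\|F\|$. In particular, $F=0$ forces $u=0$. So the system is uniquely solvable, and we set $TF=Ib$.
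\end{proof}

\medskip
\begin{proof}
[Proof of Theorem \ref{main}(c)]Keep $u_{1}$ and $N$ from the proof of (b). A fixed point of
\[
\Psi(w)=-T\left(E(u_{1}+w)-Lw\right)
\]
satisfies $\langle E(u_{1}+w),\psi\rangle=0$ for all $\psi\in\mathcal{W}$. We use the norm $\|w\|_{\ast}=\|w\|_{+}+h^{-1/6}\|w\|$. By Lemma \ref{inverse},
\begin{equation}
\|TF\|_{\ast}\lesssim\|F\|+h^{-1/6}\|F\|_{-}.\label{T}
\end{equation}
Taking $\rho=h^{1/3}$ in (\ref{C1}) gives $\|E(0)\|_{-}\lesssim h^{2/3}$. Also $\|Lu_{1}\|_{-}\lesssim\|u_{1}\|$ by symmetry. So (\ref{corrector}) gives $\|E(u_{1})\|_{-}\lesssim h^{2/3}$, and therefore $\|\Psi(0)\|_{\ast}\lesssim h^{1/80}$.

Let $\|w\|_{\ast}\leq|\log h|^{-2}$. The derivative of $\Psi$ at $w$ in the direction $w'$ is $-T(F_{1}+F_{2})$, where
\[
F_{1}=\int_{0}^{1}E''(su_{1})[u_{1},w']\,ds,\qquad F_{2}=\int_{0}^{1}E''(u_{1}+sw)[w,w']\,ds.
\]
We have $Nh^{1/6}\lesssim h^{1/24}$. The bound $|E''|\lesssim h^{-2}$ and Lemma \ref{expand}(iv) give
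\[
\|F_{1}\|\lesssim N\|w'\|\lesssim h^{1/24}\|w'\|_{\ast},\qquad\|F_{2}\|\lesssim|\log h|^{2}\|w\|_{\ast}\|w'\|_{+}.
\]

For the weak norms, note that $\langle E''[\cdot,\cdot],\cdot\rangle$ is the third derivative of $S$ and hence is symmetric. Exchange the test field with $u_{1}$ in $F_{1}$, and with $w'$ in $F_{2}$. Lemma \ref{expand}(iv) then gives
\[
\|F_{1}\|_{-}\lesssim h^{2}N^{2}|\log h|^{2}\|w'\|_{+},\qquad\|F_{2}\|_{-}\lesssim|\log h|^{2}\|w\|_{\ast}\|w'\|.
\]
By (\ref{T}), the derivative of $\Psi$ has norm $O(h^{1/24}+|\log h|^{2}\|w\|_{\ast})$. Thus $\Psi$ is a contraction of a ball of radius $O(h^{1/80})$ into itself.

Let $w$ be its fixed point. Lemma \ref{expand} gives $\max|w|\lesssim|\log h|\,h^{1/80}$ and $\|Lw\|\lesssim h^{1/80}$. The bounds on $F_{1}$ and $F_{2}$ give $\|E(u_{1}+w)\|\lesssim h^{1/80}$. So $u_{1}+w$ has the required properties, with $\beta=1/100$.
\end{proof}

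\section{Toward discrete Einstein manifolds\label{toward}}

\subsection{Earlier work}

Convergence of curvature is known when the discrete metric is sampled from a smooth one. Cheeger, M\"{u}ller, and Schrader \cite{CMS} treat geodesic edge lengths, and Gawlik and Neunteufel \cite{GN} treat the Einstein tensor of piecewise polynomial approximations. The lengths of a discrete solution are not given in this way, which is why Theorem \ref{main}(a) needs a curvature estimate.

To our knowledge, earlier convergence theorems for solutions of Regge's equations concern linearized problems. Barrett and Williams \cite{BW} studied linearized solutions on a lattice, and Christiansen \cite{Chr} proved spectral convergence for the linearization about a flat three-dimensional metric. Brewin and Gentle \cite{BG} suggested that the residuals seen in \cite{Bre} and \cite{Mil} are explained by a small, rapidly oscillating term in the discrete solution. The field $u_{1}$ is a correction of this kind. For recent convergence results on the linear Laplacians built from dual volumes, see \cite{GP} and \cite{Was}.

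In three dimensions, Izmestiev and Schlenker \cite{IS} found the signature of the Hessian of the Regge action on triangulated convex polyhedra, and Izmestiev \cite{Izm} related such Hessians to mixed volumes. In four dimensions, Dittrich, Kami\'{n}ski, and Steinhaus \cite{DKS} noticed that the Hessian for a single Pachner move has a factor which vanishes when its six vertices lie on a sphere. These are the closest precedents we know for Lemma \ref{formulas}.

\subsection{What remains open}

We have not shown that all of Regge's equations can be solved exactly near a given Einstein metric. In Theorem \ref{main}(c), the equations for vertex motions hold only up to a residual which tends to zero. Vertex motions are exact symmetries on flat space, but only approximate ones in the presence of curvature \cite{BD}. Solving the remaining equations would therefore be a condition on the placement of the vertices. We have also made no attempt to optimize $\beta$.

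The method uses both the dimension and the signature. The second formula of Lemma \ref{formulas} depends on the curvature being carried by triangles, and the convexity of $\omega$ depends on the metric being positive definite. We do not know what replaces the Delaunay condition in higher dimensions or for Lorentzian metrics.

\end{document}
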